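\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Qset}{\mathbb{Q}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Pset}{\mathbb{P}}
\newcommand{\Sset}{\mathbb{S}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Superintegrable potentials on the sphere]{Superintegrable potentials of arbitrary order on the sphere}
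\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{superintegrable systems, higher-order integrals, Calogero--Moser potentials, periods, monodromy}
\subjclass[2020]{37J35, 70H06, 20F55}

\begin{abstract}
We determine all real analytic potentials on the $d$-sphere, $d\geq 2$, whose classical Hamiltonian has $2d-1$ independent integrals polynomial in the momenta. We assume neither a bound on the order of the integrals, nor separation of variables, nor a special form of the potential. Every such potential is an orthogonal sum of Calogero--Moser potentials of finite Coxeter groups and of explicit potentials in two variables, possibly with one Kepler term. The generic system $\sum b_k/y_k^2$ is the case in which all summands depend on one variable. On the two-sphere, the only superintegrable potentials which do not separate in spherical coordinates are those of types $A_3$, $B_3$ and $H_3$.
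\end{abstract}
\maketitle

\section{Introduction}\label{se1}

Fix $d\geq2$ and consider on the unit sphere $\Sset^d\subset\Rset^{d+1}$ the classical Hamiltonian
\begin{equation}\label{1.1}
H=\tfrac12|p|^2+v(y),
\end{equation}
where $v$ is real and analytic on a connected open set. We call $v$ \emph{superintegrable} if $H$ has $2d-1$ functionally independent integrals which are polynomials in $p$ with analytic coefficients. The best known example is the generic potential $\sum_k b_k/y_k^2$. Its integrals are quadratic, and Iliev \cite{I} described their quantum versions in every dimension in terms of the Kohno--Drinfeld Lie algebra and the multivariable Racah operators.

A basic problem in the theory is to find all systems of this kind, see \cite{MPW}. For quadratic integrals there is a detailed classification in dimensions two and three \cite{KKM} and a structure theory in higher dimensions \cite{GGK,KSV,V}. Integrals of arbitrarily high order occur in the systems of Tremblay, Turbiner and Winternitz \cite{TTW} and of Post and Winternitz \cite{PW}. They also occur in the ``exotic'' relatives of these systems, whose potentials solve nonlinear equations \cite{EWY,GG,TW}, and in the angular Calogero--Moser systems \cite{F,HLN}. It was suggested in \cite{HLN} that the latter give the only superintegrable deformations of the oscillator and Kepler problems in higher dimensions. The classification results for higher-order integrals known to us fix the order, assume separation of variables, or restrict the form of the potential, as in \cite{EWY,MPY,TW}. No complete list seems to have been available even on $\Sset^2$.

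In this paper we solve the problem for \eqref{1.1} in all dimensions and for all orders. The answer is built from two kinds of functions, both homogeneous of degree $-2$. A \emph{Coxeter block} is a function
\begin{equation}\label{1.2}
\sum_{\mu}\frac{b_\mu}{(\mu\cdot y)^2},
\end{equation}
where $\mu$ runs over unit normals to the mirrors of a finite reflection group, and the real numbers $b_\mu$ are constant on orbits. A \emph{planar block} is a real branch of a function $W(\ph)/r^2$ in polar coordinates, where $W$ is defined implicitly by
\begin{equation}\label{1.3}
\ph=\ph_0+\sum_{j}c_j\arccos\sqrt{b_j/W}.
\end{equation}
Here the sum is finite and nonempty, $\ph_0\in\Cset$, the $c_j$ are positive rational numbers and the $b_j$ are distinct nonzero complex numbers. Two terms with $c_1=c_2$ give the angular potential of \cite{TTW}. Our main result, Theorem~\ref{th7.2}, says that up to an additive constant the superintegrable potentials are exactly
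\begin{enumerate}[(I)]
\item the sums of blocks defined on mutually orthogonal subspaces of $\Rset^{d+1}$;
\item the functions $\ga\cot\theta+V'$, where $\ga\in\Rset$, $\theta$ is the distance from a point $e\in\Sset^d$, and $V'$ is a sum of type (I) on $e^\perp$.
\end{enumerate}
The superintegrability of these potentials follows by known methods. The point of the theorem is that there are no others.

The proof takes place in the complex domain. The complex trajectories are algebraic curves, and at high energy they approach great circles, so the periods of $v$ along great circles are constant. This restricts the singularities of $v$. Decomposing $v$ under its monodromy group, we then write it as a sum of functions of at most two linear forms and a Kepler term. The interaction between the summands forces them to be orthogonal or related by reflections. Several of the tools are classical: Ziglin's passage to leading terms \cite{Z}, Poincar\'e--Melnikov integrals, and Kolokol'tsov's idea of counting the zeros of the leading coefficient of an integral \cite{Ko}, which we use in a higher-dimensional form. A one-dimensional precursor of the result is the theorem of Chalykh and Veselov on rational isochronous potentials \cite{CV}.

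Section~\ref{se2} reduces the problem to algebraic potentials, and Section~\ref{se3} contains the conditions on periods. We study the singularities of $v$ in Section~\ref{se4}, decompose $v$ in Section~\ref{se5} and describe the summands in Section~\ref{se6}. The classification is completed in Section~\ref{se7}.

\section{Algebra of integrals}\label{se2}

In Sections \ref{se2}--\ref{se6} we assume that $v$ is superintegrable. Scalar products are extended bilinearly to complex vectors. We write $X_G$ for the Hamiltonian vector field of $G$ and set $\xi=X_H$. The following consequence of Abhyankar's inequality \cite{Ab} plays the role of Ziglin's lemma.
\begin{enumerate}
\item[(A)] If a divisorial valuation of a finitely generated field over $\Cset$ is nontrivial on a subfield of transcendence degree $m$, then the residue field of its restriction to that subfield has transcendence degree $m-1$.
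\end{enumerate}

Let $\cA$ be the algebra of integrals polynomial in $p$, with coefficients holomorphic in a small complex neighborhood of a real point. The leading symbol $F^0$ of $F\in\cA$ is a Killing tensor, hence a polynomial in the functions $y_ip_j-y_jp_i$, see \cite{Th}. Thus the space $\cA_N$ of integrals of degree at most $N$ has dimension $O(N^{2d-1})$, and $\cA$ has transcendence degree $2d-1$. Applying (A) to the degree in $p$, we find integrals $F_1=H,F_2,\dots,F_{2d-1}$ with independent leading symbols. We can take them real, and each even or odd in $p$.

Define the Jacobian $\Delta$ of $2d-1$ integrals by
$dG_1\wedge\dots\wedge dG_{2d-1}=\Delta(G)\,\iota_\xi\mathrm{vol}$,
where vol is the Liouville form. Then $0\neq\Delta(F)\in\cA$.

\begin{Lemma}\label{le2.1}
Let $\pi$ be an irreducible factor of $\Delta(F)$, regarded as a polynomial in $p$. Let $D=\{\pi=0\}$, and let $\cO$ be the ring of fractions of elements of $\cA$ which are regular along $D$. Then $\cO$ contains $2d-2$ elements whose restrictions to $D$ are functionally independent.
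\end{Lemma}

\begin{proof}
The field $\xi$ is tangent to $D$. Suppose that $X_G$ is not tangent to $D$ for some $G\in\cO$. Choose $2d-1$ elements of $\cO$ whose Jacobian vanishes along $D$ to the least possible order. The field $X_G$ takes this Jacobian to a sum of Jacobians of the same kind, and it lowers a positive order by one. Hence the order is zero and we are done.

Assume now that every $X_G$, $G\in\cO$, is tangent to $D$. Then the restrictions to $D$ of the elements of $\cO$ are constant along $\xi$ and $X_\pi$. By (A) there are $2d-2$ fractions $g_i=G_i/G_0\in\cO$, with $G_i\in\cA$, which are algebraically independent on $D$. Suppose that they are functionally dependent there. Counting coefficients, we find polynomials $\Phi_N\neq0$ of degree at most $N$ such that $f=\Phi_N(g)|_D$ vanishes at a fixed generic point to an order $m_N$ with $m_N/N\to\infty$. As in \cite{Na}, we propagate this vanishing along chains of subvarieties of $D$. We use three kinds of links.
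\begin{enumerate}[(a)]
\item The flows of $\xi$ and $X_\pi$ preserve the order of $f$.
\item Up to a unit, $f$ is a polynomial in $p$ of degree $O(N)$. Suppose that $f$ has order $m$ along a fiber of the projection of $D$ to the sphere. Then some derivative of order $m$ restricts to a nonzero algebraic function of degree $O(N+m)$ on the fiber. So $f$ has order $O(N+m)$ at each of its points.
\item Suppose that $v$ is invariant under $SO(\Pi)$, where $\Pi$ is a real subspace of dimension at least $3$. The semisimple algebra $\mathfrak{so}(\Pi)\subset\cA$ acts on $\cA_N$ with weights $O(N)$. Up to a unit, $f$ is therefore a trigonometric polynomial of degree $O(N)$ along the orbits of a plane rotation in $\Pi$, and the estimate in (b) holds for these orbits.
\end{enumerate}
If the fields tangent to these links generate the tangent bundle of $D$, then chains of bounded length fill an open set. Thus $f=0$ for large $N$, which is a contradiction.

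Otherwise all these fields annihilate a nonconstant function $\la(y)$, which we consider near a generic real point. From $\xi\la=0$ on $D$ we get $\pi=\nabla\la\cdot p$ up to a factor, and from $X_\pi\la=0$ we get $(\nabla\la)^2=0$. Since $D$ is invariant, the level sets of $\la$ are hyperplanes $a(\la)\cdot y=0$, with $a^2=0$ and $a\cdot\nabla v=0$. Since $v$ is real, also $\bar a(\bar\la)\cdot\nabla v=0$. We have $\nabla\la=-a/(a'\cdot y)$, so the bracket of these two fields is
\[
[a,\bar a]=(a\cdot\bar a)\Bigl(\frac{a'}{a'\cdot y}-\frac{\bar a'}{\bar a'\cdot y}\Bigr),\qquad a\cdot\bar a\neq0 .
\]
Hence $v$ is annihilated by $y^\perp\cap U$, where $U=\langle a,\bar a,a',\bar a'\rangle$. If $z(\la,\bar\la)$ is a section of $U$, then the bracket of $a$ with $z-(z\cdot y)a'/(a'\cdot y)$ is a nonzero multiple of $\pd_{\bar\la}z$ modulo $U$. Thus we may replace $U$ by $U+\pd_{\bar\la}U$, and similarly by $U+\pd_\la U$. After finitely many steps $U$ is the complexification of a constant real subspace $\Pi$. It contains infinitely many null lines, so $\dim\Pi\geq3$, and $v$ is invariant under $SO(\Pi)$. By the choice of $\la$, this group preserves every line $\Cset a(\la)\subset U$, which is impossible.
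\end{proof}

\begin{Proposition}\label{pr2.2}
The potential $v$ and the coefficients of $F_1,\dots,F_{2d-1}$ are algebraic functions of $y$.
\end{Proposition}

\begin{proof}
Use the coordinates $x=(y_1,\dots,y_d)$. Let $K$ be the field generated over $\Cset(y)$ by the coefficients of the $F_i$, of $\Delta(F)$, and of the finitely many integrals provided by Lemma~\ref{le2.1}. Let $\delta$ be a derivation of $K$ over $\Cset(y)$, extended by $\delta p=0$. It is enough to show that $\delta F_i=0$ for all $i$.

There is a vector field $Y$, rational in $p$ and unique modulo $\xi$, such that $YF_i=\delta F_i$. Then $YG=\delta G$ for all $G\in K(p)$ algebraic over $\Cset(F)$. Modulo $\xi$, the field $Y$ is regular where $\Delta(F)\neq0$. Suppose that $\Delta(F)$ has order $m>0$ along $D$. Then $\Delta(F)^{1/m}$ and the functions in Lemma~\ref{le2.1} are coordinates transversal to $\xi$, and $\delta$ takes them to regular functions. So $Y$ is regular modulo $\xi$ along $D$ too, and $Y\wedge\xi$ is polynomial in $p$.

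The leading symbols are annihilated by $\delta$, so $\deg\delta F_i\leq\deg F_i-2$. Since these symbols are independent, we can choose $Y$ with $x$-components of degree at most $-2$ and $p$-components of degree at most $-1$. The $xx$-part of $Y\wedge\xi$ has negative degree and hence vanishes. Subtracting a multiple of $\xi$, we remove the $x$-components of $Y$. The $xp$-part of $Y\wedge\xi$ now shows that the $p$-components are polynomials, and so $Y=0$.
\end{proof}

\section{Periods}\label{se3}

We call an algebraic Hamiltonian \emph{algebraically integrable} if it has $2d-1$ independent algebraic integrals. This is equivalent to the algebraicity of its complex trajectories \cite{GM}. By Proposition~\ref{pr2.2} and a rescaling of $p$, the Hamiltonian $\frac12|p|^2+gv$ has this property for every constant $g$ and every branch of $v$.

In the next lemma the coordinates, the time and the energy may be rescaled with $\ep$. Loops are taken on a finite cover on which all functions involved are single-valued.

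\begin{Lemma}\label{le3.1}
Let $H_\ep=H_0+o(1)$ be an algebraic family of algebraically integrable Hamiltonians.
\begin{enumerate}[{\rm (i)}]
\item $H_0$ is algebraically integrable, and a loop on a generic trajectory of $H_0$ deforms to a loop on every nearby trajectory of $H_\ep$.
\item If $H_\ep+\ep^m h+o(\ep^m)$, $m>0$, is another such family, then the periods $\oint h\,dt$ are locally constant on the energy levels of $H_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Applying (A) to the order in $\ep$, we obtain $2d-1$ integrals of $H_\ep$ with independent limits. This gives (i). Thus the holonomy of the loop is trivial for both families. The difference of the two holonomies is, to leading order, $\ep^m$ times the Hamiltonian field of $\oint h\,dt$ on the space of trajectories of a given energy. This gives (ii).
\end{proof}

Our periods will reduce to beta integrals, and we use the following standard fact.
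\begin{enumerate}
\item[(B)] Let $a,b\in\Qset$, neither a positive integer. Then $z^{a-1}(1-z)^{b-1}dz$ has a nonzero period, unless $a,b\notin\Zset$ and $a+b\in\Zset_{\leq0}$.
\end{enumerate}
In particular, the substitution $z=s^\al$ shows that for $\al<0$
\begin{equation}\label{3.1}
\int\frac{ds}{\sqrt{1-s^\al}}\ \text{ is algebraic only if }\ \al=-\frac{2}{2l+1},\quad l\in\Zset_{\geq0}.
\end{equation}

We regard $v$ as an algebraic function on $\Pset^d$. We set $V=v/y^2$, which is homogeneous of degree $-2$, and $Q=\{y^2=0\}$. The solutions of $\ddot y=-\nabla V$ project to the trajectories of $H$, whose time $\tau$ satisfies $v\,d\tau=V\,dt$. For a line $y+tk$ we put $L^2=y^2k^2-(y\cdot k)^2$.

\begin{Definition}\label{de3.2}
An algebraic function $U$, homogeneous of degree $-2$, is \emph{admissible} if the periods of $L\,U(y+tk)\,dt$ are locally constant functions of the line. It is \emph{exact} if they vanish.
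\end{Definition}

Linear combinations of branches of admissible functions are admissible. An admissible function whose branches are holomorphic at generic points of $Q$ is exact, because $L\to0$ when the line becomes tangent to $Q$.

\begin{Proposition}\label{pr3.3}
The function $V$ is admissible. If its branches are holomorphic at generic points of $Q$ and $S(y,k)$ is an algebraic solution of $k\cdot\nabla S=V$, then $(\nabla S)^2dt$ has zero periods on every generic line.
\end{Proposition}

\begin{proof}
By Lemma~\ref{le3.1}, the periods of $V\,dt$ along the trajectories of $\frac12|p|^2+gv$ depend only on $g$ and the energy. For $g=0$ this is the first statement. If $V$ is exact, then the variation $\delta y$ of the line at $g=0$ is single-valued, and we can take $\delta\dot y=-\nabla S$. The derivative of the period with respect to $g$ is $\oint\nabla V\cdot\delta y\,dt=\oint(\nabla S)^2dt$. By homogeneity in $k$ it equals $c/L^3$. It stays finite as $L\to0$, so $c=0$.
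\end{proof}

Note that this proof uses only algebraic integrability.

\section{Singularities of the potential}\label{se4}

Let $\Sigma\neq Q$ be an irreducible hypersurface with local equation $s=0$. Near a generic point of $\Sigma$, a branch of $V$ is a Puiseux series in $s$. We call the least exponent $\al$ in this series the \emph{order} of the branch. We say that $\Sigma$ is \emph{isotropic} if its normal vectors are null. In that case it is ruled by null lines, the \emph{generators}, which are the integral curves of $\nabla s$.

\begin{Proposition}\label{pr4.1}
Suppose that $\Sigma$ is not isotropic and $\al<0$. Then $\al=-2/(2l+1)$ with $l\in\Zset_{\geq0}$. If $\al=-2$ and $\Sigma$ is a hyperplane $\mu\cdot y=0$, $\mu^2=1$, then the branch is an even Laurent series in $\mu\cdot y$ with constant leading coefficient, and $\mu$ is real.
\end{Proposition}

We call such a hyperplane, and also its normal $\mu$, a \emph{mirror}. The reflection in a mirror fixes one branch of $V$, and therefore permutes all branches.

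\begin{proof}
Blowing up a generic point of $\Sigma$ gives the Hamiltonian $\frac12p^2+as^\al$ on $\Cset^d$. The other coordinates move uniformly, so the time is algebraic along its trajectories and \eqref{3.1} applies.

Let $\al=-2$ and $s=\mu\cdot y$. Suppose that $s^\be$ is the first term with $\be\notin2\Zset$. We apply Lemma~\ref{le3.1}(ii) to the branch and its reflected image. On the limiting trajectories $s^2=2ht^2+a/h$, where $h$ is the energy of the normal motion. By (B), $\oint s^\be dt=Ch^{-1-\be/2}$ with $C\neq0$. This is not constant at fixed total energy, so the series is even. The residue of $V\,dt$ is now $(k\cdot\nabla a)/(k\cdot\mu)^2$. It is a constant multiple of $1/L$ only if $a$ is constant.

Finally, $\bar\mu$ is a mirror as well. If $\mu$ is not real, then $\mu\cdot\bar\mu>1$. The two reflections then produce infinitely many mirrors, which is impossible.
\end{proof}

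For isotropic hypersurfaces we use both the polynomial form of the integrals and the reality of $v$.

\begin{Proposition}\label{pr4.2}
If $\Sigma$ is isotropic then $\al\geq-1$, and $\al>-1$ when $\Sigma$ is a hyperplane. If $d=2$, there are at most two isotropic lines along which some branch has order $\al\leq-1/2$.
\end{Proposition}

\begin{proof}
A simple pole $a/s$ on a hyperplane has residue $a/(k\cdot\nabla s)$, which is not a constant multiple of $1/L$. So assume that $\al\leq-1/2$ and $\al\neq-1$.

\emph{Step 1: an estimate for the integrals.}
Choose analytic coordinates $(s,w,x)$ on the complex sphere such that all level sets of $s$ are isotropic and $x\in\Cset^{d-2}$ is constant on their generators. After a change of $w$ we have
\[
H=\Omega\,\bigl[Pp_w+q(p_x)+s^\al(1+o(1))\bigr].
\]
Here $\Omega\neq0$, $q$ is a quadratic form, and $P-p_s$ is linear in $p_w,p_x$. Let $F$ be a polynomial in $F_1,\dots,F_{2d-1}$, of degree $N$ in $p$, continued to the branch under consideration. Eliminating $p_w$, we can write
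\begin{equation}\label{4.1}
F=\sum_{j+|n|+2l\leq N}F_{jnl}(s,w,x)\,P^jp_x^nH^l,
\end{equation}
where $j$ may be negative. Eliminating $P$ gives a sum of the same form in powers of $p_w$.

Put $\rho=\ep^{(1+\al)/2}$ and $M=\max(\rho,\rho^{-1})$, and rescale
\[
s\sim\ep,\qquad p_w\sim\rho,\qquad P\sim\rho/\ep,\qquad p_x\sim M,\qquad H\sim M^2 .
\]
If $\al<-1/2$ then $M^2=o(\ep^\al)$. If $\al=-1/2$, we achieve this by taking $M=\rho^{-1}\ep^\eta$ and letting $\eta\to0$ at the end. In the limit $x$, $p_x$, $H$ and $p_w$ are constant, while $\dot s=p_w$ and $\dot w=P=-s^\al/p_w$.

The leading part of $F$ is an integral of this flow, and it is homogeneous under the rescaling. So its coefficient of $p_x^nH^l$ has the form
\[
p_w^{m}\,f\Bigl(w+\frac{s^{1+\al}}{(1+\al)p_w^2},\,x\Bigr).
\]
This is a Laurent polynomial in $p_w$. Hence $f$ is a polynomial in its first argument, and if $f\neq0$ then the monomial $p_w^m$ does occur. The two eliminations give $\pm m+|n|+2l\leq N$. Therefore $F=O(M^N)$, and \eqref{4.1} yields
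\begin{equation}\label{4.2}
F_{jnl}=O\bigl(s^{\,j\min(1,-\al)}\bigr)\qquad\text{if }j+|n|+2l=N .
\end{equation}

\emph{Step 2: multiplicities.}
Write $F^0=|p|^{2l}G$, where $G$ is not divisible by $|p|^2$, and let $N'=\deg G$. The null line through $y$ with direction $p$ defines the totally null plane in $\Cset^{d+2}$ spanned by $(y,i)$ and $(p,0)$. Let $\cN$ be the variety of totally null planes; it has dimension $2d-3$. Then $G$ is a form of degree $N'$ in the Pl\"ucker coordinates on $\cN$. By (A), the ratios of such forms of equal degree contain $2d-3$ independent functions.

The generators of $\Sigma$ form a Legendrian subvariety $\Gamma\subset\cN$, given by $s=p_x=0$. By \eqref{4.2}, every $G$ has multiplicity at least $N'\min(1,-\al)$ along $\Gamma$. Since the $F_i$ are real, the same holds along the complex conjugate $\bar\Gamma$.

If $d=2$, then $G$ is a form of degree $N'$ on the conic of null angular momenta, where it has $2N'$ zeros. Four zeros of multiplicity at least $N'/2$ would make all ratios constant. Isotropic lines come in conjugate pairs, so the last statement follows.

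\emph{Step 3: conics.}
Suppose that $\al<-1$. Take a smooth point of $\Gamma$ and a point of $\bar\Gamma$ close to its conjugate. Choose bases $e_1,e_2$ and $f_1,f_2$ of these two planes with $e_i\cdot f_j=\delta_{ij}$. The planes
\[
\langle e_1+tf_2,\ e_2-tf_1\rangle,\qquad t\in\Pset^1,
\]
form a conic in $\cN$. On this conic $G$ has degree $2N'$ and vanishes to order at least $N'$ at $t=0$ and at $t=\infty$. So all ratios are constant on it.

To reach a contradiction, we show that these conics fill an open subset of $\cN$. Take $f_i=\bar e_i$ and $T=\langle e_1,e_2,f_1,f_2\rangle^\perp$. The tangent space of $\Gamma$ is a Lagrangian subspace $\Lambda\subset T\oplus T$ for the form $a_1\cdot b_2-a_2\cdot b_1$. Variations $a\in\Lambda$ and $\bar b\in\bar\Lambda$ of the two ends move a point of the conic by $(a_1+t\bar b_2,\,a_2-t\bar b_1)\in T\oplus T$. If this vanishes, then pairing $a$ with $b$ gives $t(|b_1|^2+|b_2|^2)=0$. For $t\neq0$ the variations thus give $2d-4$ independent directions transversal to the conic.
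\end{proof}

\begin{Proposition}\label{pr4.3}
Near a generic point of $Q$, every branch of $v$ is holomorphic, and it is constant on $Q$. Suppose that a branch is singular along a hypersurface $\Sigma\neq Q$ which is not a hyperplane. Then $d\geq3$, $\Sigma$ is isotropic, and the following statements hold.
\begin{enumerate}[{\rm (i)}]
\item $v=u+\sigma$, where $u$ and $s^{1/2}\sigma$ are holomorphic and $\sigma$ has order $-1/2$.
\item On the tangent spaces of $\Sigma$, the spherical Hessian of $s$ equals $\kappa$ times the metric, with $\kappa\neq0$.
\item On a generator, $u=c+c'/w^2$, where $w$ is an affine parameter vanishing at the focal point $y-\nabla s/\kappa$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Consider lines close to a simple tangent line of $\Sigma$ or $Q$. On them $s$ is approximately a multiple of $t^2-\ep$. All branches are admissible, so we can treat each class of exponents modulo $\Zset$ separately. Let $as^\be$ be the first singular term of $V$ in a given class. By (B), it produces a period of exact order $\ep^{\be+1/2}$, unless $\be\in\{-3/2,-5/2,\dots\}$.

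For $Q$ we have $L\sim\ep^{1/2}$. So either $\be=-1$, in which case $a$ is constant when $s=y^2$, or $\be\leq-3/2$ is a half-integer. In the second case use horospherical coordinates, in which the metric is $(dx^2-dz^2)/z^2$ and $v\sim f(x)z^{-m}$ with $m\geq1$. Blowing up a point with $z=0$ gives $\frac12z^2(p_x^2-p_z^2)+fz^{-m}$ with $f$ constant. Its trajectories of zero energy are transcendental, by \eqref{3.1} with $\al=-m-2$. This proves the statement about $Q$.

For $\Sigma$ we have $L\neq0$, so $\be\leq-1/2$ is a half-integer. By Propositions \ref{pr4.1} and \ref{pr4.2}, $\Sigma$ is isotropic and $\be=-1/2$. For $d=2$ isotropic curves are lines. On a trajectory tangent to $\Sigma$, the period of $\sigma\,d\tau$ around the point of contact is
\begin{equation}\label{4.3}
2\pi i\,a\big/\sqrt{\ddot s/2}.
\end{equation}
It is constant for geodesics of unit speed, which gives (ii).

Let $\Psi(g_1,g_2)$ be the holonomy of this loop for $\frac12|p|^2+g_1u+g_2\sigma$. Then $\Psi(g_1,0)$ is the identity. So is $\Psi(g,\pm g)$, since $u\pm\sigma$ are branches of $v$. Hence the mixed second derivative of $\Psi$ vanishes at the origin. This means that the derivative of \eqref{4.3} with respect to $g_1$, taken at $g_1=g_2=0$, is constant at fixed energy $h$. For $g_2=0$ we have $\ddot s=2\kappa(h-g_1u)-g_1\nabla s\cdot\nabla u$. Since $\nabla s/\kappa=w\pd_w$, we find that $2u+w\pd_wu$ is constant, which gives (iii).
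\end{proof}

\section{Decomposition of the potential}\label{se5}

For a complex unit vector $e$ we set $r_e=\sqrt{y^2-(e\cdot y)^2}$ and $K_e=(e\cdot y)/r_e=\cot\theta$. The function $K_e/y^2$ is admissible, since the Kepler problem is superintegrable. We call the hypersurfaces $\Sigma$ in Proposition~\ref{pr4.3} \emph{curved}. Let $v^*$ be the average of $v$ over the normal subgroup of the monodromy group generated by the loops around them.

\begin{Proposition}\label{pr5.1}
We have $v=v^*+\ga K_e$, where $\ga$ is a constant and $e$ is real.
\end{Proposition}

\begin{proof}
The proof of Proposition~\ref{pr4.3} shows that $\sigma$ is determined by its constant period \eqref{4.3}. We may assume that a curved hypersurface $\Sigma$ exists.

Let $d\geq4$. By Proposition~\ref{pr4.3}(ii), the differential of the focal point $e=y-\nabla s/\kappa$ takes values in $\Cset\nabla s$. If $e$ were not constant, it would describe a curve, and the direction of $\nabla s$ would depend on one parameter. But this direction depends on $d-2\geq2$ parameters. So $\Sigma$ is the cone $r_e^2=0$ and $\sigma$ is a multiple of $K_e$. It follows that $v-v^*$ is a linear combination of functions $K_e$, whose signs can be changed independently by monodromy. For $e'\neq\pm e$, the function $K_{e'}$ is not rational on a generic generator of the cone of $e$. By Proposition~\ref{pr4.3}(iii) there is only one cone. It is therefore real.

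Let $d=3$. Then $\Sigma$ consists of the points $y$ for which the plane $y^\perp$ is tangent to an irreducible curve $C\subset Q$ of degree $m\geq2$. Identify $Q$ with $\Pset^1\times\Pset^1$, so that $y^\perp$ is given by a polynomial $Y(\eta,\zeta)$ of bidegree $(1,1)$. Evaluating
\[
\frac{Y_\eta\,d\eta-Y_\zeta\,d\zeta}{Y_\eta\,d\eta+Y_\zeta\,d\zeta}
\]
at the $m$ points of $C\cap y^\perp$, we obtain algebraic functions $v_1(y),\dots,v_m(y)$. On a great circle $Y=e^{i\tau}l_+(\eta)n_+(\zeta)+e^{-i\tau}l_-(\eta)n_-(\zeta)$ with linear $l_\pm,n_\pm$, and
\[
2i\,v_j\,d\tau=d\log\frac{l_-n_+}{l_+n_-}.
\]
So $v_j/y^2$ is admissible. Where the first two points collide, $v_1-v_2$ has order $-1/2$, and hence $\sigma$ is a multiple of it. Consequently $v-v^*$ is a sum of expressions $\sum_jc_jv_j$, one for each curved hypersurface, and in each of them the $c_j$ are not all equal. The loops around $\Sigma$ generate all permutations of the points of $C\cap y^\perp$, see \cite[Chapter III]{ACGH}. They fix $v^*$ and the points on the other curves.

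We claim that there are no two disjoint pairs of indices with $c_1\neq c_2$ and $c_i\neq c_j$, where the second pair belongs to a curve $C'$, possibly equal to $C$. Suppose that there are, and take a generic generator on which the first two points coincide. Permute the remaining points of $C'$ and apply Proposition~\ref{pr4.3}(iii). We see that all differences of the corresponding functions $v_j$ are rational in $w$. These functions are permuted transitively by the monodromy in $w$, so they are all equal. There are two cases.

If $C'\neq C$, take $w=\infty$. Then $y^\perp$ is tangent to $Q$, and $v_j=1$ or $v_j=-1$ according to the ruling on which the $j$th point lies. Both values occur, which is a contradiction.

If $C'=C$, take the point of the generator at which $y^\perp$ osculates $C$. One of the remaining $v_j$ has a pole there, hence all of them do. So a generic osculating plane is tangent to $C$ at a second point. Differentiating this incidence, we find that the second point lies on the tangent line at the first. Then all tangent lines of $C$ lie in $Q$, which is impossible.

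By the claim there is only one curve $C$, so $C=\bar C$. Moreover, if $m\geq4$ then exactly one $c_j$ differs from all the others. For real $y$, conjugation acts on $C\cap y^\perp$ without fixed points. It preserves the relation $c_i=c_j$, which says that the transposition $(i,j)$ fixes $v$. Hence $m=2$. Then $\Sigma$ is a real cone and $v-v^*=\ga K_e$.
\end{proof}

For a two-dimensional subspace $E\subset\Cset^{d+1}$, a \emph{function on $E$} means a function of the linear forms $\mu\cdot y$, $\mu\in E$.

\begin{Proposition}\label{pr5.2}
There are constants $c$, $\ga$ and a real unit vector $e$ such that
\begin{equation}\label{5.1}
V=\frac{c+\ga K_e}{y^2}+V_0+\sum_EV_E,\qquad V_0=\sum_{\text{mirrors }\mu}\frac{b_\mu}{(\mu\cdot y)^2}.
\end{equation}
Here $E$ runs over finitely many planes, and $V_E$ is a nonzero exact function on $E$ with trace zero. Every nonzero isotypic component of $V_E$ under the monodromy group has a double pole on a mirror $\mu\in E$.
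\end{Proposition}

\begin{proof}
The function $V^*=v^*/y^2$ is branched only along an arrangement of hyperplanes. Let $V_\chi\neq0$ be its isotypic component for a nontrivial irreducible representation $\chi$ of the monodromy group. Note that $V_\chi$ is a linear combination of branches of $V$.

Choose an infinitesimal rotation $X$ with $XV_\chi\neq0$. Since $V_\chi$ is admissible, $XV_\chi$ is exact. On a generic line, $XV_\chi\,dt$ has a unique primitive of type $\chi$. This primitive is rational and homogeneous of degree $-1$ in $k$. So it has a pole along a hypersurface in the variety of lines. Its leading coefficient there is constant along each line, because $XV_\chi$ does not depend on $k$. Thus $\chi$ has a vector fixed by the monodromy of a generic line of this hypersurface.

A line which misses all flats of codimension two of the arrangement carries the whole monodromy group. So our hypersurface consists of the lines meeting one such flat $E^\perp$. The monodromy of a generic line meeting $E^\perp$ is that of a generic hyperplane containing $E^\perp$. This is a normal subgroup, so $\chi$ is trivial on it. Hence $V_\chi$ is rational over a finite cover of the pencil $\Pset(E)$. The plane $E$ is unique, since it is spanned by the normals to the branch hyperplanes of $\chi$. Let $V_E$ be the sum of the components which belong to $E$.

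The function $y^2V_E$ has trace zero and is constant on each component of the preimage of $Q$ in this cover. If the generic fiber of $Q\dashrightarrow\Pset(E)$ is irreducible, then the preimage is irreducible and the constant is zero. Otherwise $d=2$ and $E=e^\perp$ for a complex unit vector $e$. There are then at most two components, and they are distinguished by the sign of $K_e=\pm i$. In that case we subtract a multiple of $K_e/y^2$ from $V_E$. In both cases $V_E$ is now holomorphic along $Q$, hence exact.

Next, $V_E$ has no pole on a hyperplane outside the pencil. Indeed, simple poles contradict exactness. By Propositions \ref{pr4.1} and \ref{pr4.2}, the only other possibility is a double pole with constant coefficient. This coefficient has trace zero on the irreducible preimage of the hyperplane, so it vanishes.

Thus $V_E$ is a polynomial in linear coordinates $x$ complementary to the forms $\mu\cdot y$, $\mu\in E$. Consider its part of top degree in $x$ on lines with $x$ constant. It has a nonconstant algebraic primitive, which must have a pole. So it has order less than $-1$ along some hyperplane of the pencil. By the same two propositions, this is a mirror and the leading coefficient is constant. Hence $V_E$ does not depend on $x$. This argument applies also to each isotypic component.

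The component of $V^*$ for the trivial representation is rational. After we subtract $c/y^2$ and the double poles, it is exact and has at most simple poles, so it vanishes. Finally, let $d=2$. Each term $K_e$ produces branches of order at most $-1/2$ along the two lines $r_e^2=0$. By Proposition~\ref{pr4.2} there is at most one such term, and so $e$ is real.
\end{proof}

\begin{Proposition}\label{pr5.3}
Suppose that $\ga\neq0$. Then $e$ is not a mirror. If $d\geq3$, then all mirrors and all planes $E$ are orthogonal to $e$.
\end{Proposition}

\begin{proof}
If a branch of $V$ is even in $e\cdot y$, then so is the normalized trace of $r_eV$. This trace is $\ga(e\cdot y)/y^2$ plus a function independent of $e\cdot y$, so it is not even.

Let $d\geq3$. By Proposition~\ref{pr4.3}(iii), the restrictions of $V_0$ and of each $V_E$ to a generic generator $e+wa$ are rational in $w$, with no pole at $w\neq0$. If $E$ is not orthogonal to $e$, then the generator maps birationally to $\Pset(E)$. So $V_E$ would be rational with trace zero, which is impossible. The statement about $V_0$ gives $\mu\cdot e=0$ or $\mu=\pm e$ whenever $b_\mu\neq0$.
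\end{proof}

\section{Planar terms}\label{se6}

Fix a plane $E$ in \eqref{5.1}, and expand a branch of $V$ near a generic point of $E^\perp$ into terms homogeneous in the forms $\mu\cdot y$, $\mu\in E$. By Propositions \ref{pr4.1} and \ref{pr4.2}, the lowest degree is $-2$. The term $U_E$ of this degree is $V_E$ plus a combination of the functions $(\mu\cdot y)^{-2}$, where $\mu\in E$ are mirrors. In particular, $U_E$ is not rational.

\begin{Proposition}\label{pr6.1}
The plane $E$ is nondegenerate. In complex polar coordinates on $E$ we have $U_E=W(\ph)/r^2$, where $W$ satisfies \eqref{1.3}.
\end{Proposition}

\begin{proof}
Suppose that $E$ is degenerate. It contains a mirror $\mu$, so it is spanned by $\mu$ and a null vector $a$ orthogonal to $\mu$. Put $z=1/(a\cdot y)$ and $\ph=z\,\mu\cdot y$, so that $U_E=z^2W(\ph)$. If $d\geq3$, we blow up a generic point of $E^\perp$ on the complex sphere. If $d=2$, the metric is $(d\ph^2-dz^2)/z^2$ and $v=z^2(W+o(1))$ as $z\to\infty$, and we translate $z$ to infinity. In both limits the trajectories satisfy
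\[
dz=\mathrm{const}\cdot\frac{d\ph}{\sqrt{I-W}},
\]
where $I$ is an arbitrary constant. So this form has no periods.

Expand $\ph$ in powers of $W-W_*$ and let $I\to W_*$. By (B), every singular term has an exponent in $\{-1/2,-3/2,\dots\}$. By Proposition~\ref{pr4.2}, $W=o(1/\ph)$ as $\ph\to\infty$. Hence $\ph$ is holomorphic for $W\neq0$, bounded at $W=\infty$, and its only singular term at $W=0$ is $W^{-1/2}$. Thus $\ph=\ph_0+CW^{-1/2}$ and $U_E$ is rational, which is a contradiction.

So $E$ is nondegenerate, and the blow-up shows that the potential $W(\ph)/r^2$ is algebraically integrable in the plane. Put $J^2=p_\ph^2+2W$ and $dT=dt/r^2=d\ph/p_\ph$. Then
\begin{equation}\label{6.1}
\frac{d}{dT}\Bigl(p_r+\frac{iJ}{r}\Bigr)=-iJ\Bigl(p_r+\frac{iJ}{r}\Bigr),
\end{equation}
so $e^{iJT}$ is algebraic along the trajectories. Let $K=\Cset(e^{i\ph},W)$. Take the norm of $e^{iJT}$ and divide it by its image under $p_\ph\mapsto-p_\ph$. We obtain $f\in K(p_\ph,J)$ and an integer $N>0$ such that, for fixed $J$,
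\[
d\log f=iNJ\,\frac{d\ph}{p_\ph},\qquad f(p_\ph)f(-p_\ph)=1 .
\]
We have $K(p_\ph,J)=K(z)$ with $z=J+p_\ph$, and the involution is $z\mapsto2W/z$. The form $d\log f$ is regular over generic values of $\ph$. So, apart from $z=0$ and $z=\infty$, the zeros and poles of $f$ lie over constant values $J=J_j$. Therefore
\[
f=C\,z^{m_0}\prod_j\Bigl(\frac{z-z_j^+}{z-z_j^-}\Bigr)^{m_j},\qquad z_j^\pm=J_j\pm\sqrt{J_j^2-2W},
\]
where $C$ depends only on $\ph$. Letting $J\to\infty$ in $d\log f$, we see that $C$ is proportional to $e^{iN\ph}$. The relation $f(p_\ph)f(-p_\ph)=1$ becomes
\[
e^{2iN\ph}\,W^{m_0}\prod_j(z_j^+/z_j^-)^{m_j}=\mathrm{const}.
\]
If $m_0\neq0$, then $W$ is unbounded along an isotropic hyperplane, contrary to Proposition~\ref{pr4.2}. Finally, $z_j^+/z_j^-=e^{2i\ph_j}$, where $\cos^2\ph_j=J_j^2/(2W)$. This gives \eqref{1.3}.
\end{proof}

We say that $E$ is \emph{cyclic} if $V_E$ is branched only along the two isotropic hyperplanes of the pencil.

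\begin{Proposition}\label{pr6.2}
If $E$ is not cyclic, then it is real and orthogonal to all other planes in \eqref{5.1}. If moreover $\ga\neq0$, then it is orthogonal to $e$.
\end{Proposition}

\begin{proof}
We show that $V-U_E$ is invariant under the rotations of $E$. If it is not, let $r^mf(\ph)$, $m>-2$, be the first term of its expansion which depends on $\ph$. Along the trajectories of $H$ we have
\[
d\bigl(\tfrac12p_\ph^2+W\bigr)=-p_\ph\,\pd_\ph(V-U_E)\,d\tau .
\]
By Lemma~\ref{le3.1}(i), the form $r^{m+2}df$ has no periods on the trajectories of $W/r^2$. On these trajectories $1/r$ is proportional to $\sin J(T-T_0)$, with $T_0$ arbitrary.

Let $\ph_*$ be a finite branch point of $W$. By \eqref{1.3}, there is an integer $l\geq1$ such that $\ph-\ph_*$ is asymptotic to a multiple of $(W-W_*)^{l+1}$ or of $W^{-l-1/2}$. Put $I=J^2/2$. In the first case set $W-W_*=(I-W_*)(1+z^2)$ and let $I\to W_*$. In the second case set $I/W=1+z^2$ and let $I\to\infty$. After rescaling $T$ and $f$, we find in both cases that $(T-T_0)^{-m-2}dg$ has no periods, where
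\[
T=\int_0^z(1+z^2)^l\,dz,\qquad g=(1+z^2)^{\be},\qquad 0\neq\be\in\Qset .
\]

Let $T_\pm=T(\pm i)$. Expand $g$ in powers $(T-T_+)^a$ and let $T_0\to T_+$. By (B), every exponent $a\notin\Zset_{\geq0}$ satisfies $a\leq m+1$. So there are only finitely many such exponents. Let $z_0(T)$ be the branch which maps the segment $[T_+,T_-]$ onto $[i,-i]$, and let $z_1(T)$ be obtained from it by one turn around $T_+$. Then $g(z_0)-g(z_1)$ is a finite sum of powers of $T-T_+$, so it is holomorphic at $T_-$.

The preimage of the segment under the polynomial $T$ is a tree, so $z_1(T_-)\neq-i$. Thus $g(z_1)$ is holomorphic and nonzero at $T_-$. It follows that $g(z_0)$ is holomorphic at $T_-$, where it must vanish. By the symmetry $z\mapsto-z$, it is holomorphic at $T_+$ as well. Then $g(z_0)=g(z_1)$, which is false at $T_-$. This proves the invariance.

The branch hyperplanes of $V-U_E$ are therefore fixed by the rotations of $E$. Their normals lie in $E^\perp$ or are null vectors in $E$. A nondegenerate plane other than $E$ which is spanned by such vectors lies in $E^\perp$. The plane $\bar E$ occurs in \eqref{5.1} and is not orthogonal to $E$, so $\bar E=E$. For $d=2$, the last statement follows by applying the same remark to the branch lines of $K_e$. For $d\geq3$ it is contained in Proposition~\ref{pr5.3}.
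\end{proof}

\begin{Corollary}\label{co6.3}
If $\ga\neq0$, then all mirrors and all planes $E$ are orthogonal to $e$.
\end{Corollary}

\begin{proof}
It remains to treat $d=2$. The reflection in a mirror preserves the pair of lines in Proposition~\ref{pr4.2}, which is $r_e^2=0$. Since $e$ is not a mirror, all mirrors lie in $e^\perp$. A plane $E\neq e^\perp$ would be cyclic and would contain only one mirror. Then all poles of $W$ are congruent modulo $\pi$, so the numbers $c_j$ in \eqref{1.3} are integers. Their sum $n$ is at least $2$, because $U_E$ is not rational. On suitable branches $e^{\pm2i\ph}$ is asymptotic to a multiple of $W^n$ as $W\to0$. So $V_E$ has order $1/n-1\leq-1/2$ along both isotropic lines of its pencil. This contradicts Proposition~\ref{pr4.2}.
\end{proof}

\begin{Proposition}\label{pr6.4}
The planes in \eqref{5.1} are real and mutually orthogonal.
\end{Proposition}

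\begin{proof}
Let $V'=V_0+\sum V_E$. If $\ga\neq0$ and $d=2$, we use Corollary~\ref{co6.3}. If $\ga\neq0$ and $d\geq3$, the trajectories of $H$ project to the trajectories of the potential $V'$ on the unit sphere of $e^\perp$, so the latter are algebraic. In that case we work in $e^\perp$. In all remaining cases Proposition~\ref{pr3.3} therefore applies to $V'$, and every isotypic component of $(\nabla S)^2dt$ has zero periods.

By Proposition~\ref{pr6.2} we need to consider only cyclic planes. An isotypic component of $V_E$ then belongs to a character, which is branched along both isotropic hyperplanes of the pencil. Its contribution to $S$ is $F(\ph)/L_E$. Here $F$ is a primitive with the same character, and $L_E$ is the angular momentum of the line in $E$.

Take components $V_1$, $V_2$ with characters $\chi_1$, $\chi_2$ on cyclic planes $E_1$, $E_2$ which have no common null line. Let $S_1$, $S_2$ be their contributions to $S$. The part of $(\nabla S)^2$ with character $\chi_1\chi_2$ is
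\begin{equation}\label{6.2}
2\,\nabla S_1\cdot\nabla S_2+R.
\end{equation}
The term $R$ comes from the two other ways to group the four null lines into two planes. Let $s_j$ be a null linear form on $E_j$, and let $\zeta_j\neq1$ be the value of $\chi_j$ on a loop around $s_j=0$. We integrate \eqref{6.2} over the Pochhammer loop around the points $s_1=0$ and $s_2=0$.

Suppose first that $E_1$ is not real, and take $E_2=\bar E_1$. Mirrors are real, so both planes contain exactly one mirror $\mu$, which spans $E_1\cap E_2$. Both $V_j$ have a double pole on it, with coefficients $b_j\neq0$. Take lines on which $\mu\cdot y=\ep(t-t_0)$ and which tend to a generic line in $\mu^\perp$. The limit meets $E_j^\perp$ at $t=t_j$, where $t_1\neq t_2$. We lead the loop along a fixed path from $t_1$ to $t_2$, and around the point $s_j=0$ on a circle of radius comparable to $\ep$.

On that circle $\nabla S_j=O(\ep^{-2})$ by homogeneity. On the path $\nabla S_j=O(\ep^{-3})$ uniformly. Away from $t_j$ the pole of $F$ dominates, and we find
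\[
\ep^3\,\nabla S_j\longrightarrow b_j\,\mu\Bigl(\frac1{(t-t_0)^2}-\frac1{(t_j-t_0)^2}\Bigr).
\]
The planes which occur in $R$ do not contain $\mu$. So their angular momenta stay away from zero, and $R=O(\ep^{-2})$ by Proposition~\ref{pr4.2}. Hence $\ep^6$ times the period tends to $2(1-\zeta_1)(1-\zeta_2)b_1b_2$ times
\[
\int_{t_1}^{t_2}\Bigl(\frac1{(t-t_0)^2}-\frac1{(t_1-t_0)^2}\Bigr)\Bigl(\frac1{(t-t_0)^2}-\frac1{(t_2-t_0)^2}\Bigr)dt .
\]
For large $t_0$ this integral is asymptotic to $-\frac23(t_2-t_1)^3t_0^{-6}\neq0$. This contradiction shows that all planes are real.

Now let $E_1\neq E_2$ be real. The planes in the other two groupings are not real, so $R=0$. Take lines close to a generic point of $s_1=s_2=0$. There $\nabla S_j$ is asymptotic to a nonzero multiple of $s_j^{\al_j}\nabla s_j$, where $\al_j>-1$ is not an integer. By (B), the period vanishes only if $\nabla s_1\cdot\nabla s_2=0$. This holds for all choices of $s_1$ and $s_2$, so $E_1\perp E_2$.
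\end{proof}

\section{Superintegrable potentials on the sphere}\label{se7}

We first verify that the potentials listed in the introduction are superintegrable. We use ladder functions, as in \cite{KKM2}.

\begin{Proposition}\label{pr7.1}
The potentials of types {\rm(I)} and {\rm(II)} are superintegrable.
\end{Proposition}

\begin{proof}
We claim that a sum $V'$ of blocks on $\Rset^n$ has $2n-1$ independent polynomial integrals, homogeneous under dilations. For a Coxeter block this is the superintegrability of the rational Calogero--Moser system \cite{CFS}, and for the zero potential it is clear. For a planar block put $\ph_j=\arccos\sqrt{b_j/W}$. In the notation of \eqref{6.1},
\[
d\log(p_\ph\cos\ph_j+iJ\sin\ph_j)=iJ\,d\ph_j/p_\ph .
\]
If $N$ is a common denominator of the $c_j$, it follows that
\[
(p_r+iJ/r)^N\prod_j(p_\ph\cos\ph_j+iJ\sin\ph_j)^{Nc_j}
\]
is an integral. Write it as $G_0+JG_1$, with $G_0$ and $G_1$ polynomial in the momenta. Both are integrals, and one of them is independent of the energy and $J^2$. For an orthogonal sum with energies $h_i$ and dilation generators $D_i=y^{(i)}\cdot p^{(i)}$, we add the integrals $h_1D_i-h_iD_1$. This proves the claim.

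Now let $r=|y|$, and let $J^2/2$ be the Hamiltonian with potential $V'$ on $\Sset^{n-1}$. A homogeneous integral has the form $F=\sum_jf_j\,p_r^jr^{j-\nu}$, where the $f_j$ are polynomial in the momenta on $\Sset^{n-1}$. The top power of $p_r$ in the equation $\dot F=0$ shows that the largest $j$ equals $\nu$. So we can write
\[
J^\nu F=\sum_{l=0}^{\nu}\Lambda_l\,(p_r+iJ/r)^l(p_r-iJ/r)^{\nu-l},
\]
where $\Lambda_l$ is polynomial in $J$ and the momenta on $\Sset^{n-1}$. By \eqref{6.1}, each of these functions satisfies $d\Lambda/dT=i\omega J\Lambda$ with an integer frequency $\omega$. Replacing $J$ by $-J$ changes the sign of $\omega$.

The integrals $F$ together with $r$ have rank $2n$. Hence the functions $\Lambda$ and $J$ have rank $2n-2$. Their monomials of frequency zero are integrals on $\Sset^{n-1}$, and they have rank $2n-3$. Separating even and odd powers of $J$ as above, we obtain polynomial integrals. For $n=d+1$ this settles type (I).

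For type (II) take $n=d$. Then $H=\frac12p_\theta^2+J^2/(2\sin^2\theta)+\ga\cot\theta$ and $dT=d\tau/\sin^2\theta$. The functions $R_\pm=Jp_\theta\pm i(J^2\cot\theta+\ga)$ satisfy $dR_\pm/dT=\mp iJR_\pm$. Thus $H$, $J$ and the products $\Lambda R_\pm^{|\omega|}$, where the sign is that of $\omega$, are integrals of rank $2d-1$. We conclude as before.
\end{proof}

We can now state the classification.

\begin{Theorem}\label{th7.2}
Let $d\geq2$, and let $v$ be a real analytic function on a connected open subset of $\Sset^d$. The Hamiltonian \eqref{1.1} has $2d-1$ functionally independent integrals polynomial in the momenta if and only if, up to an additive constant, $v$ is a branch of one of the following functions:
\begin{enumerate}[{\rm (I)}]
\item a sum of Coxeter blocks \eqref{1.2} and planar blocks \eqref{1.3} on mutually orthogonal subspaces of $\Rset^{d+1}$;
\item $\ga\cot\theta+V'$, where $\ga\in\Rset$, $\cos\theta=e\cdot y$ with $e\in\Sset^d$, and $V'$ is a sum of type {\rm(I)} on $e^\perp$.
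\end{enumerate}
\end{Theorem}

\begin{proof}
In view of Proposition~\ref{pr7.1}, only the necessity remains. Consider the decomposition \eqref{5.1}. By Proposition~\ref{pr6.4} the planes $E$ are real and mutually orthogonal. The reflection in a mirror $\mu$ permutes the branches of $V$. Hence it preserves $V_0$ and permutes the planes. A plane and its reflected image share a real line, so they coincide. Thus $\mu\in E$ or $\mu\perp E$ for each $E$.

The terms of $V_0$ with $\mu\in E$, together with $V_E$, add up to $U_E$. By Proposition~\ref{pr6.1} this function is given by \eqref{1.3}. The remaining terms of $V_0$ have real normals orthogonal to all planes $E$, and their sum is invariant under the reflections in these normals. So the reflections generate a finite group, and the sum has the form \eqref{1.2}. If $\ga\neq0$, then all these summands are functions on $e^\perp$ by Corollary~\ref{co6.3}. The summands are determined by $v$ and by the real subspaces on which they are defined, so they are real, and so are $c$ and $\ga$.
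\end{proof}

\begin{Corollary}\label{co7.3}
Up to an additive constant, a superintegrable potential on $\Sset^2$ is a Coxeter block of type $A_3$, $B_3$ or $H_3$, or has one of the forms
\[
\frac{b}{\cos^2\theta}+\frac{W(\ph)}{\sin^2\theta},\qquad\qquad \ga\cot\theta+\frac{W(\ph)}{\sin^2\theta},
\]
where $W$ is zero or is given by \eqref{1.3}.
\end{Corollary}

\begin{proof}
The irreducible reflection groups of rank three are $A_3$, $B_3$ and $H_3$. A nonzero Coxeter block in the plane satisfies \eqref{1.3}, either with one term or with two terms and $c_1=c_2$.
\end{proof}

\begin{Remark}[The generic system]\label{re7.4}
For a potential of type (I), write $\Rset^{d+1}$ as an orthogonal sum of $m$ subspaces, each carrying a block or the zero potential. Let $r_k$ be the radius and $I_k$ the angular Hamiltonian in the $k$th subspace. Then
\[
H=\frac12\sum_{i<j}(r_ip_{r_j}-r_jp_{r_i})^2+\sum_{k=1}^m\frac{I_k}{r_k^2}.
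\]
This is the generic system on $\Sset^{m-1}$ with the parameters $b_k$ replaced by commuting integrals. In particular, the symmetry algebra contains the classical counterparts of the Kohno--Drinfeld generators and of the Gaudin subalgebras studied in \cite{I}.
\end{Remark}

\begin{Remark}[Complex and quantum systems]\label{re7.5}
The reality of $v$ cannot be dropped. For instance, $(y_1+iy_2)^{-2}$ is superintegrable on the complex sphere and violates Proposition~\ref{pr4.2}. Theorem~\ref{th7.2} also constrains quantum systems. If $-\frac{\hbar^2}{2}\Delta_{\Sset^d}+v$ has $2d-1$ symmetries which depend polynomially on $\hbar$ and have independent classical limits, then $v$ is of type (I) or (II). The theorem does not classify potentials which are superintegrable only for a fixed value of $\hbar$, where Painlev\'e transcendents appear \cite{EWY,TW}.
\end{Remark}

\end{document}
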